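\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\EW}{\mathbb{E}_{\rm WP}^g}
\newcommand{\Prob}{\mathrm{Prob}_{\rm WP}^g}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Th}{\mu_{\rm Th}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
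\newtheorem*{rem*}{Remark}

\begin{document}

\title[The Mirzakhani function in large genus]{Large genus asymptotics for the Mirzakhani function on random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mirzakhani function $B(X)$ is the leading constant in the count of simple closed multi-geodesics on a closed hyperbolic surface $X$. We determine its exponential order as the genus $g$ tends to infinity:
\begin{enumerate}
\item a Weil-Petersson generic surface has $(6g-6)!\,B(X)=(3/\pi^2+o(1))^{2g}$;
\item the second moment of $B$ is the square of its mean, up to a factor $e^{o(g)}$;
\item the formula in (1) holds along every sequence of surfaces whose systoles tend to infinity, such as principal congruence covers.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

Let $X\in\M_g$ be a closed hyperbolic surface of genus $g$. The number of integral simple closed multi-geodesics on $X$ of length at most $L$ is asymptotic to $B(X)L^{6g-6}$, where
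\[
B(X):=\Th\{\lambda\in\ML\,;\ \ell_X(\lambda)\le1\}
\]
is the Thurston measure of the unit ball in the space of measured laminations. Mirzakhani \cite{Mir08} proved that the number $s_X(L,\gamma)$ of multi-geodesics of a given topological type $\gamma$ satisfies
\begin{equation}\label{count}
s_X(L,\gamma)\sim\frac{c(\gamma)}{b_g}B(X)L^{6g-6}\qquad(L\to\infty).
\end{equation}
Here $b_g=\int_{\M_g}B(X)dX$ and $c(\gamma)=\lim L^{6-6g}\int_{\M_g}s_X(L,\gamma)dX$, both integrals being taken for the Weil-Petersson measure. The topological factor $c(\gamma)/b_g$ has been studied in depth for large $g$ by Delecroix, Goujard, Zograf and Zorich \cite{DGZZ22}. Our subject is the geometric factor $B(X)$, known as the \emph{Mirzakhani function}.

\subsection{Typical value}
Write $\Prob$ and $\EW$ for the Weil-Petersson probability and expectation on $\M_g$. The mean of $B$ is known, through its relation to Masur-Veech volumes (see Subsection \ref{sub:wp}).

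\begin{thm*}[\cite{Mir08b,DGZZ21,Agg21,MZ15}]
As $g\to\infty$,
\begin{equation}\label{mean}
\EW[B]\asymp\frac{1}{(6g-6)!}\Big(\frac{3}{\pi^2}\Big)^{2g}.
\end{equation}
\end{thm*}

\noindent This leaves open whether the mean is typical or is carried by exponentially rare surfaces. The function $B$ is unbounded, and the pointwise estimates in \cite{Mir08,AA20} have constants depending on $g$. To our knowledge, the typical value of $B$ was not known to better than a factor exponential in $g$. Our main result is the following.

\begin{theorem}\label{main}
For every $\eps>0$,
\[
\lim_{g\to\infty}\Prob\Big(X\in\M_g\,;\ e^{-\eps g}\le\frac{B(X)}{\EW[B]}\le e^{\eps g}\Big)=1.
\]
Equivalently, $\big((6g-6)!\,B(X)\big)^{1/(2g)}$ converges in probability to $3/\pi^2$.
\end{theorem}

\noindent By \eqref{count}, it follows that on a generic surface, for all types $\gamma$ at once,
\[
e^{-\eps g}\le\lim_{L\to\infty}\frac{s_X(L,\gamma)}{\EW[s_X(L,\gamma)]}\le e^{\eps g}.
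\]
Earlier counts of simple closed geodesics on a generic surface, due to Wu and Xue \cite{WX22}, apply to lengths well below $\sqrt g$, where most closed geodesics are simple.

\subsection{Second moment}
Arana-Herrera and Athreya \cite{AA20} proved that $a_g:=\int_{\M_g}B(X)^2dX$ is finite and that it governs the correlations of the counts $s_X(L,\gamma)$. They raised the problem of evaluating $a_g$ and of finding its behavior in large genus. We solve the large genus problem on the exponential scale.

\begin{theorem}\label{second}
As $g\to\infty$,
\[
\EW[B^2]=e^{o(g)}\,\EW[B]^2 .
\]
That is, $a_g=e^{o(g)}\,b_g^2/V_g$, where $V_g$ is the volume of $\M_g$.
\end{theorem}

\subsection{Deterministic sequences}
A sequence of closed hyperbolic surfaces $X_i$ \emph{Benjamini-Schramm converges} to $\Hy$ if, for each $R$, the proportion of the area of $X_i$ on which $\inj<R$ tends to $0$.

\begin{theorem}\label{determ}
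Suppose that $X_i\in\M_{g_i}$ Benjamini-Schramm converges to $\Hy$, and that $\sum\log(1/\ell(\gamma))=o(g_i)$, where $\gamma$ runs over the simple closed geodesics of $X_i$ of length at most $1$. Then
\[
\lim_{i\to\infty}\big((6g_i-6)!\,B(X_i)\big)^{1/(2g_i)}=\frac{3}{\pi^2}.
\]
\end{theorem}

\noindent The hypotheses hold whenever the systoles tend to infinity. Examples are the congruence surfaces of Buser and Sarnak \cite{BS94} and towers of normal covers with trivial intersection. Some hypothesis on very short geodesics is necessary, since $B$ is proper. Theorem \ref{determ} is an analogue of the approximation theorems of L\"uck \cite{Luc94} for Betti numbers and of Lyons \cite{Lyo05} for spanning trees.

\medskip
\noindent{\bf Strategy on the proofs.}
Nie, Wu and Xue \cite{NWX} compared a count of simple closed geodesics with its mean by the second moment method. Their key step concerns intersecting pairs, to which Mirzakhani's integration formula does not apply. They resolve such a pair into a simple multi-geodesic of no greater length, and then control the multiplicity of the resolution. Their curves have length of order $\log g$, and the pairs that matter meet in four points.

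In our problem the lengths tend to infinity, and so do the intersection numbers. We work on all of $\ML$ at once, where the two steps, resolution and control of multiplicity, have analogues. A lamination $\lambda$ is determined by the gradient $q_\lambda$ of its length function, which is a quadratic differential on $X$. We resolve a pair $\lambda,\mu$ into the lamination $\lambda*\mu$ with gradient $q_\lambda+q_\mu$. Then
\[
\ell_X(\lambda*\mu)\le\ell_X(\lambda)+\ell_X(\mu),
\]
and $\lambda\mapsto\lambda*\mu$ is a bijection preserving the Thurston measure. Consequently $B(X)$ is the total mass of a log-concave measure on the space of quadratic differentials.

We use log-concavity to show that $\frac1g\log B(X)$ depends only on the local geometry of $X$, apart from an explicit contribution of short geodesics. This replaces a direct computation of the second moment. The surfaces with atypical local geometry are handled by Mirzakhani's formula and a volume bound from \cite{NWX}. The constant $3/\pi^2$ is then read off from \eqref{mean}.

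\subsection*{Plan of the paper.}
Section \ref{sec:prel} collects background. Section \ref{sec:res} expresses $B$ as a log-concave integral, and Section \ref{sec:vol} bounds the contribution of surfaces with many short geodesics. Section \ref{sec:reg} treats a regularized integral, which is compared with the true one in Sections \ref{sec:low} and \ref{sec:up}. The three theorems are deduced in Subsection \ref{sub:proofs}, and Section \ref{sec:q} lists some questions.

\section{Preliminaries}\label{sec:prel}

Throughout, $n=6g-6$ and $A=\area(X)=2\pi n/3$. The letter $C$ denotes universal constants, and subscripts indicate any further dependence. Expectations other than $\EW$ are written $\E$.

\subsection{Quadratic differentials}
Let $Q(X)$ be the space of holomorphic quadratic differentials on $X$. We write $q(v)\in\C$ for the value of $q$ on a unit tangent vector $v$, and $|q|(x)$ for its modulus at $x$. Let $\|q\|_1$ and $\|q\|$ be the $L^1$ and $L^2$ norms of $|q|$, and $\langle\cdot,\cdot\rangle$ the Hermitian $L^2$ product. The form $\re\langle\cdot,\cdot\rangle$ makes $Q(X)$ a Euclidean space of dimension $n$, with Lebesgue measure $dq$. Lifts to $\Hy$ are denoted by the same letters.

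In a unit disc coordinate $z$ centered at $x\in\Hy$, write
\[
q=\sum_{j\ge0}c_j(q,x)z^jdz^2 .
\]
Rotating the coordinate changes each $c_j$ by a phase. The mean of $|q|^2$ over the circle $|z|=r$ is $\frac1{16}(1-r^2)^4\sum_j|c_j|^2r^{2j}$. Its integral over $x\in X$ equals $\|q\|^2$ for every $r$, by invariance of the Liouville measure. Comparing coefficients gives
\begin{equation}\label{jet}
\int_X|c_j(q,x)|^2dx=16\binom{j+3}{3}\|q\|^2 .
\end{equation}

We use the following standard facts about the Bergman projection $P$ onto $Q(X)$; see \cite{Kra72}. For a suitable multiple $e_j^x$ of $z^jdz^2$, and every bounded measurable quadratic differential $\psi$ on $X$,
\begin{equation}\label{berg}
c_j(P\psi,x)=\int_{\Hy}\psi\,\overline{e_j^x},\qquad |e_j^x|(y)\le C_je^{-2d(x,y)} .
\end{equation}
The reproducing kernel of $Q(X)$ is the Poincar\'e series of the kernel of the disc, which has pointwise norm $\frac3{4\pi}\cosh^{-4}(d(x,y)/2)$.

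\subsection{Measured laminations}
For $\lambda\in\ML$ define $q_\lambda\in Q(X)$ by
\[
\langle\varphi,q_\lambda\rangle=\int\varphi(\dot\gamma)\,ds\,d\lambda(\gamma)\qquad(\varphi\in Q(X)),
\]
where $ds$ is arc length along the leaves. Up to a universal factor, $q_\lambda$ is the differential at $X$ of the function $\ell_\lambda$ on the Teichm\"uller space $\T_g$ (see \cite{Wol10}). Kerckhoff \cite{Ker92} proved that $\lambda\mapsto q_\lambda$ is a homeomorphism from $\ML$ onto $Q(X)$. For a simple closed geodesic $\gamma$, the cosine formula \cite{Wol83,Ker83} gives
\begin{equation}\label{cos}
|\im\langle q_\lambda,q_\gamma\rangle|\le C\,i(\lambda,\gamma).
\end{equation}

\subsection{Log-concave measures}
Let $V$ be a convex function on a Euclidean space of dimension $n$, and let the random vector $q$ have density $e^{-V}/Z$. We write $\Ent$ for differential entropy.

\begin{itemize}
\item[(L1)] Integration by parts gives $\E V(q)\le V(0)+n$, with equality if $V$ is positively homogeneous of degree one.
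\item[(L2)] (Borell \cite{Bor74}.) Every seminorm satisfies $\E|q|^2\le C(\E|q|)^2$.
\item[(L3)] Every random vector $Y$ satisfies $\log Z\ge\Ent(Y)-\E V(Y)$, with equality for $Y=q$. In particular $\Ent(Y)\le\log(2e\,\E|Y|)$ for real $Y$.
\item[(L4)] (Dalalyan \cite[Theorem 1]{Dal17}.) Suppose $\eps\le\nabla^2V\le L$ and $0<h\le1/L$. Put $Y_0=0$ and $Y_{t+1}=Y_t-h\nabla V(Y_t)+\sqrt{2h}\,\xi_t$, with independent standard Gaussian vectors $\xi_t$. Then $Y_t$ and $q$ can be coupled so that
\[
(\E\|Y_t-q\|^2)^{1/2}\le(1-\eps h)^t(\E\|q\|^2)^{1/2}+\frac{2L}{\eps}\sqrt{hn}.
\]
\end{itemize}

\subsection{Weil-Petersson volumes}\label{sub:wp}
Let $V_{h,l}(x_1,\dots,x_l)$ be the volume of the moduli space of genus $h$ surfaces with boundary lengths $x_i$, and put $V_{h,l}=V_{h,l}(0)$. We need
\begin{gather}
V_{h,l}(x)\le e^{(x_1+\dots+x_l)/2}V_{h,l},\qquad V_g\asymp g^{-1/2}(2g-3)!\,(4\pi^2)^{2g-2},\label{vol1}\\
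V_{h,l}\le C\,(r-1)!\,(4\pi^2)^r\quad\text{where } r=2h-2+l .\label{vol2}
\end{gather}
The estimates \eqref{vol1} are \cite[Lemma 3.2]{Mir13} and \cite[Theorem 1.2]{MZ15}. For \eqref{vol2}, it is shown in \cite[Section 4]{NWX} that $V_{h,l}$ is at most a universal multiple of the volume with the same $r$ and with $l\in\{0,1\}$, to which \cite{MZ15} applies.

Mirzakhani's integration formula \cite{Mir07} will be used as an inequality. If $\Gamma$ is an ordered $k$-tuple of disjoint, non-isotopic simple closed curves and $\omega\ge0$, then
\begin{equation}\label{mif}
\int_{\M_g}\sum_{(\alpha_i)\in\mathrm{Mod}\cdot\Gamma}\ \prod_i\omega(\ell_X(\alpha_i))\,dX\le\int_{\R_+^k}V(\Gamma,x)\prod_i\omega(x_i)x_i\,dx_i .
\end{equation}
Here $V(\Gamma,x)$ is the product of the volumes attached to the complementary pieces.

Finally, the Masur-Veech volume of the principal stratum of quadratic differentials equals $2(6g-6)(4g-4)!\,2^{4g-3}b_g$ by \cite{Mir08b,DGZZ21}. It is asymptotic to $\frac4\pi(\frac83)^{4g-4}$ by \cite{Agg21}. With \eqref{vol1} and Stirling's formula this yields \eqref{mean}:
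\[
(6g-6)!\,\frac{b_g}{V_g}\asymp\sqrt g\,\binom{6g-7}{2g-3}\Big(\frac43\Big)^{4g}(4\pi^2)^{-2g}\asymp\Big(\frac3{\pi^2}\Big)^{2g}.
\]

\section{Resolution of intersecting laminations}\label{sec:res}

\subsection{Multiplicity}
The first lemma is a consequence of work of Bonahon and of S\"ozen and Bonahon.

\begin{lemma}\label{mult}
The map $\lambda\mapsto q_\lambda$ sends $\Th$ to $\kappa_g\,dq$, where $\kappa_g>0$ depends only on $g$.
\end{lemma}

\begin{proof}
Each coordinate of $q_\lambda$ is the integral of a smooth function on $T^1X$ against $ds\,d\lambda$. By \cite{Bon97}, such an integral has a one-sided derivative along every path in $\ML$ that has a tangent vector $\alpha$. The derivative is obtained by replacing $\lambda$ with the transverse H\"older distribution $\alpha$. So the map is pointwise Lipschitz in train track charts, and hence sends null sets to null sets.

Almost every $\lambda$ is maximal. At such a point the tangent vectors form the space $\mathcal H(\lambda)$ of transverse cocycles, and the map is differentiable, with derivative $\alpha\mapsto q_\alpha$. As for measures, $q_\alpha$ is a universal multiple of the differential of the length function $\ell_\alpha$ on $\T_g$.

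Let $\sigma_\lambda:\T_g\to\mathcal H(\lambda)$ be the shear coordinates and $\omega_{\rm Th}$ the Thurston symplectic form. Then $\ell_\alpha=\omega_{\rm Th}(\alpha,\sigma_\lambda(\cdot))$ by \cite{Bon96}. By \cite{SB01}, $\sigma_\lambda^*\omega_{\rm Th}$ is a fixed multiple of the Weil-Petersson form. Hence $\alpha\mapsto q_\alpha$ is symplectic up to a fixed factor. The measures $\Th$ and $dq$ are multiples of the two symplectic volumes, with factors depending only on $g$ (see \cite{MT19} for $\Th$). The Jacobian is therefore almost everywhere a constant depending only on $g$, and the change of variables formula concludes the proof.
\end{proof}

\subsection{Length}
Let $g_s$ be the geodesic flow. Call a probability measure $\nu$ on the circle $T^1_xX$ \emph{balanced} if $\int v\,d\nu(v)=0$. Define
\begin{gather*}
f_{q,x}(v):=\int_0^\infty e^{-s}\re q(g_sv)\,ds\qquad(v\in T^1_xX),\\
F(q,x):=\max_{\nu\text{ balanced}}\int f_{q,x}\,d\nu,\qquad N(q):=\int_XF(q,x)\,dx .
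\end{gather*}
The function $N$ is convex and positively homogeneous.

\begin{proposition}\label{length}
For every $\lambda\in\ML$ we have $\ell_X(\lambda)=N(q_\lambda)$.
\end{proposition}

\noindent The convexity of length as a function of $q_\lambda$ goes back to Thurston \cite{Thu86}. The identity is a form of Mess's correspondence \cite{Mes07}, as developed in \cite{BS16,BF20}. We give a direct proof.

\begin{proof}
By continuity we may assume that $\lambda$ is a weighted multi-geodesic. For a function or distribution $u$, put $Du=\nabla^2u-u\,g_X$, where $g_X$ is the metric. Let $w$ be the continuous solution on $X$ of $\Delta w-2w=ds\,d\lambda$. Integrating over $X$ gives $\ell_X(\lambda)=-2\int_Xw$. So it suffices to prove that $F(q_\lambda,x)=-2w(x)$ for $x\notin\lambda$.

Lift to $\Hy$. Let $h(y)\ge0$ be the weighted sum of $\sinh d(y,\gamma)$ over the leaves $\gamma$ separating $y$ from $x$. Then $Dh=\mathbf n\otimes\mathbf n\,ds\,d\lambda$, where $\mathbf n$ is the unit conormal to the leaves. Hence $u=h-w$ satisfies $\Delta u=2u$, and $Du$ is a smooth traceless Codazzi tensor which descends to $X$. Thus $Du=\re q'$ for some $q'\in Q(X)$.

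For $\varphi\in Q(X)$, the tensor $\re\varphi$ is traceless and divergence free, so it is orthogonal to $Dw$. Pairing it with $Du$ gives $2\re\langle\varphi,q'\rangle=-\re\langle\varphi,q_\lambda\rangle$. Therefore $q'=-q_\lambda/2$.

Along the ray with initial vector $v\in T^1_x$ we have $u''-u=\re q'(g_sv)$. Solving this equation, and using that $w$ is bounded, we get
\[
\lim_{s\to\infty}\frac{h(g_sv)}{\cosh s}=u(x)+du_x(v)+f_{q',x}(v).
\]
The left side is nonnegative. It vanishes if $v$ points to an ideal point of the complementary region containing $x$. That region lies in the convex hull of its ideal points, so these directions carry a balanced measure. It follows that $\min_\nu\int f_{q',x}\,d\nu=-u(x)=w(x)$, as required.
\end{proof}

Lemma \ref{mult} and Proposition \ref{length} give the two properties of $\lambda*\mu$ stated in the introduction. We use them in the following form.

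\begin{corollary}\label{BZ}
Put $Z(X):=\int_{Q(X)}e^{-N(q)}dq$. Then $n!\,B(X)=\kappa_gZ(X)$.
\end{corollary}

\begin{proof}
By homogeneity, $\int_{\ML}e^{-\ell_X(\lambda)}d\Th=n!\,B(X)$. Now change variables.
\end{proof}

\subsection{Local approximation}
Parametrize $T^1_xX$ by the angle $\theta$ in the disc coordinate. Substituting $r=\tanh(s/2)$ in the definition of $f_{q,x}$ gives
\begin{equation}\label{fourier}
f_{q,x}(\theta)=\re\sum_{j\ge0}\frac{c_j(q,x)\,e^{i(j+2)\theta}}{(j+1)(j+2)(j+3)} .
\end{equation}
For $m\ge4$, define $F_m$ and $N_m$ in the same way as $F$ and $N$, after convolving $f_{q,x}$ with the Fej\'er kernel. This multiplies the $j$-th term by $(1-\frac{j+2}m)^+$. So $F_m(q,x)$ is a convex, positively homogeneous, Lipschitz and rotation invariant function of the finite jet
\[
c(q,x)=(c_0(q,x),\dots,c_{m-3}(q,x)).
\]

\begin{lemma}\label{approx}
For all $X$ and $q\in Q(X)$,
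\[
\tfrac16\|q\|_1\le N_m(q)\le N(q)\le C\sqrt n\,\|q\|,\qquad N(q)-N_m(q)\le C\sqrt{n/m}\,\|q\| .
\]
\end{lemma}

\begin{proof}
The convolution of a balanced measure with the Fej\'er kernel is balanced, so $F_m\le F$. Testing against the balanced density $\frac1{2\pi}(1+\cos(2\theta+\arg c_0))$ gives $F_m\ge(1-\frac2m)|c_0|/12\ge|q|/6$, since $|c_0|=4|q|$.

By \eqref{jet}, the modulus of the $j$-th coefficient in \eqref{fourier} has integral at most $C(j+1)^{-3/2}\sqrt n\,\|q\|$ over $X$. Summing over $j$ bounds $N$. Summing with the weights $\min(1,\frac{j+2}m)$ bounds $N-N_m$.
\end{proof}

\section{Weil-Petersson volume}\label{sec:vol}

Fix a small universal constant $\ell_0<1/e$, to be specified in Lemma \ref{collar}. A simple closed geodesic of length at most $\ell_0$ is called \emph{short}. Short geodesics are pairwise disjoint. Let $k(X)$ be their number, and put
\[
S(X):=\sum_{\gamma\text{ short}}\log\frac1{\ell(\gamma)\log(1/\ell(\gamma))}\ \ge0 .
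\]
For $R\ge1$, let $k_R(X)$ be the largest size of a family of disjoint simple closed geodesics of length at most $2R$ that contains all the short ones. We call $X$ \emph{$R$-planar} if $\area\{\inj<R\}\le A/R$.

\begin{lemma}\label{thin}
We have $\area\{\inj<R\}\le C_R\,k_R(X)$.
\end{lemma}

\begin{proof}
Fix a family realizing $k_R(X)$. If $\inj(x)<R$, a shortest loop at $x$ is homotopic to a simple closed geodesic $\beta$ of length less than $2R$. The point $x$ lies in the image of the tube $\sinh(\ell(\beta)/2)\cosh d(\cdot,\beta)\le\sinh R$, whose area is at most $4\sinh R$. This accounts for the case where $\beta$ is in the family.

Otherwise $\ell(\beta)>\ell_0$, and $\beta$ meets a member of the family by maximality. Then $x$ is within distance $C_R$ of that member, whose length is at most $2R$.
\end{proof}

\begin{proposition}\label{expmom}
For fixed $R\ge1$ and $K\ge0$, we have $\EW\big[e^{Kk_R+2S}\big]\le e^{o(g)}$. In particular, $X$ is $R$-planar with probability tending to $1$.
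\end{proposition}

\begin{proof}
Let $\omega(x)$ equal $e^K(x\log x)^{-2}$ on $(0,\ell_0]$, equal $e^K$ on $(\ell_0,2R]$, and vanish elsewhere. Then $I:=\int\omega(x)e^xx\,dx$ is finite. The function $e^{Kk_R+2S}$ is at most the sum of $\prod\omega(\ell(\gamma_i))$ over all families of disjoint simple closed geodesics. By \eqref{mif} and \eqref{vol1}, its expectation is at most $1+\sum_{k\ge1}I^kW_k$, where
\[
W_k:=\frac1{k!\,V_g}\sum_\Gamma V(\Gamma,0)
\]
and $\Gamma$ runs over the types of ordered $k$-tuples.

Put $r=2g-2$. A type is determined by a partition of the $2k$ sides of the curves into $s\le k+1$ pieces, together with the absolute Euler characteristics of the pieces. Let the $v$-th piece have $l_v$ sides and absolute Euler characteristic $r_v\ge\max(1,l_v-2)$. Then $\sum l_v=2k$ and $\sum r_v=r$. By \eqref{vol1} and \eqref{vol2},
\[
W_k\le C^k\sqrt g\sum_{s,(l_v),(r_v)}\frac{(2k)!}{k!\,s!\,(r-1)!}\prod_v\frac{(r_v-1)!}{l_v!}.
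\]
Put $m_v=(l_v-3)^+\le r_v-1$. Then
\[
\prod_v\frac{(r_v-1)!}{l_v!}\le\prod_v\frac{(r_v-1)!}{m_v!}\le\frac{(r-s)!}{(\sum m_v)!}\le\frac{(r-s)!}{((2k-3s)^+)!}.
\]
Since $r-1\ge k/3$, we have $(r-s)!/(r-1)!\le(3e/k)^{s-1}$. Also $1/s!\le e^kk^{-s}$ and $1/k!\le e^kk^{-k}$. So each summand is at most
\[
C^kk^{\min(3s,2k)-k-2s}\le C^kk^{-k/3}.
\]

There are at most $4^k$ choices of $s$ and $(l_v)$. For any $\delta\in(0,1)$, there are at most $\binom{r-1}{s-1}\le\delta^{-k}e^{\delta r}$ choices of $(r_v)$. Hence
\[
\sum_kI^kW_k\le\sqrt g\,e^{\delta r}\sum_k(CI/\delta)^kk^{-k/3}.
\]
The last series converges and does not depend on $g$. As $\delta$ is arbitrary, the first assertion follows. The second follows from Lemma \ref{thin} and Markov's inequality.
\end{proof}

\section{A regularized integral}\label{sec:reg}

Convolve $F_m$, as a function of the jet, with a radial mollifier of small support. This gives a smooth, convex, rotation invariant function $G_m$ with bounded gradient and Hessian, such that $F_m\le G_m\le F_m+1/m$. For $0<\eps\le1$ put
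\[
\Phi_m(q):=\int_XG_m(c(q,x))\,dx,\qquad Z_{m,\eps}(X):=\int_{Q(X)}e^{-\Phi_m(q)-\frac\eps2\|q\|^2}dq .
\]
Let $\E_{m,\eps}$ be the expectation for the corresponding probability measure. Note that
\begin{equation}\label{crude}
N_m\le\Phi_m\le N_m+3n/m,\qquad Z_{m,\eps}\le(2\pi/\eps)^{n/2}.
\end{equation}

\begin{proposition}\label{local}
For each $m$ and $\eps$ there is a number $\zeta(m,\eps)$ such that, along every sequence that Benjamini-Schramm converges to $\Hy$,
\[
\lim\frac1n\log Z_{m,\eps}(X)=\zeta(m,\eps),\qquad\limsup\frac1n\E_{m,\eps}\|q\|^2\le C .
\]
The constant $C$ does not depend on $m$ or $\eps$.
\end{proposition}

\noindent The proof uses Langevin dynamics, a standard tool for convex Gibbs measures (see, e.g., \cite{FS97}).

\begin{proof}
For $\beta\in[0,1]$, let $\E_\beta$ refer to the potential $V_\beta=\beta\Phi_m+\frac\eps2\|q\|^2$. Then
\begin{equation}\label{interp}
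\log Z_{m,\eps}=\frac n2\log\frac{2\pi}\eps-\int_0^1\E_\beta\Phi_m\,d\beta .
\end{equation}
By \eqref{jet}, $\Phi_m$ is $C_m\sqrt n$-Lipschitz and $\eps\le\nabla^2V_\beta\le C_m$. By (L1), $\E_\beta\|q\|^2\le Cn/\eps$. So, given $\eta>0$, (L4) provides $h$ and $t$ independent of $X$, and a coupling, with
\begin{equation}\label{couple}
\E\|Y_t-q\|^2\le\eta^2n .
\end{equation}

\textbf{Step 1. The law of $Y_t$ at points of large injectivity radius.}
By \eqref{berg}, the lift of $\nabla\Phi_m(q)$ is
\[
\Psi(q)=\int_{\Hy}\sum_j\partial_jG_m(c(q,y))\,e_j^y\,dy,
\]
where $\partial_jG_m\in\C$ is the gradient in the variable $c_j$. This formula makes sense for every holomorphic quadratic differential on $\Hy$. It does not involve $X$, it commutes with orientation preserving isometries, and $|\Psi(q)|\le C_m$ everywhere. By dominated convergence, $\Psi$ is continuous for locally uniform convergence. Hence the lift of $Y_t$ is a fixed continuous function of the lifts of $\xi_0,\dots,\xi_{t-1}$. Moreover $Y_t$ is a fixed multiple of a standard Gaussian vector of $Q(X)$, plus a differential whose supremum norm is bounded independently of $X$.

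A standard Gaussian vector $\xi$ of $Q(X)$ is a complex Gaussian field, whose covariance is twice the reproducing kernel. Consider pointed surfaces $(X,x)$ with $\inj(x)\to\infty$, lifted so that $x$ is the center of the disc. The orbit of $x$ is $2\inj(x)$-separated, so the nontrivial terms of the Poincar\'e series have sum tending to $0$ locally uniformly. Thus $\xi$ converges in law to the Gaussian field of the disc, and $\E|\xi|(x)^2\to\frac3{2\pi}$.

It follows that $Y_t$ converges in law too. Its jet at $x$ has uniformly Gaussian tails, so
\[
\E\,G_m(c(Y_t,x))\to\phi,\qquad\sigma_t(x):=(\E|Y_t|(x)^2)^{1/2}\to\varsigma .
\]
The constants $\phi$ and $\varsigma$ depend only on $m,\eps,\beta,h,t$.

\textbf{Step 2. Integration over $X$.}
Along a Benjamini-Schramm convergent sequence, there are sets $U\subset X$ of area $o(n)$ outside which $\inj\to\infty$ uniformly. We have $\int_X\E|\xi|^2=n=\frac3{2\pi}A$, so Step 1 gives $\int_U\E|\xi|^2=o(n)$. Hence $\int_U\sigma_t^2=o(n)$. By \eqref{jet} and the Cauchy-Schwarz inequality, also $\int_U\E\,G_m(c(Y_t,x))dx=o(n)$. Therefore
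\[
\E\,\Phi_m(Y_t)=\phi A+o(n),\qquad\|\sigma_t-\varsigma\|_{L^2(X)}=o(\sqrt n).
\]

By \eqref{couple}, $|\E_\beta\Phi_m-\E\,\Phi_m(Y_t)|\le C_m\eta n$. Since $\eta$ is arbitrary, $\frac1n\E_\beta\Phi_m$ converges, and its limit does not depend on the sequence. It is bounded uniformly in $\beta$, so \eqref{interp} proves the first assertion.

\textbf{Step 3. The $L^2$ bound.}
Take $\beta=\eta=1$ and put $\sigma(x)=(\E_{m,\eps}|q|(x)^2)^{1/2}$. By \eqref{couple} and Step 2, $\|\sigma-\varsigma\|_{L^2(X)}\le2\sqrt n$ eventually. By (L2), Lemma \ref{approx} and (L1),
\[
\int_X\sigma\le C\,\E_{m,\eps}\|q\|_1\le C\,\E_{m,\eps}\Phi_m\le Cn .
\]
Hence $\varsigma\le C$, and $\E_{m,\eps}\|q\|^2=\|\sigma\|_{L^2(X)}^2\le Cn$ eventually.
\end{proof}

\section{Lower bound}\label{sec:low}

\begin{proposition}\label{lower}
For all $m$ and $\eps$, along every sequence that Benjamini-Schramm converges to $\Hy$,
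\[
\liminf\frac1n\log Z(X)\ge\zeta(m,\eps)-Cm^{-1/2}.
\]
\end{proposition}

\begin{proof}
We have $Z\ge Z_{m,\eps}\,\E_{m,\eps}\,e^{-(N-\Phi_m)}$. By Jensen's inequality and Lemma \ref{approx},
\[
\log Z\ge\log Z_{m,\eps}-C\sqrt{n/m}\,(\E_{m,\eps}\|q\|^2)^{1/2}.
\]
Now apply Proposition \ref{local}.
\end{proof}

\section{Upper bound}\label{sec:up}

The upper bound holds on all of $\M_g$, and records the effect of each short geodesic precisely enough for the second moment.

\begin{proposition}\label{upper}
Given $\delta>0$ and $m\ge4$, there are $\eps\in(0,1]$ and $K>0$ such that, for all $g\ge2$ and $X\in\M_g$,
\[
\log Z(X)\le\log Z_{m,\eps}(X)+(\delta+3/m)\,n+K\,k(X)+S(X).
\]
\end{proposition}

\subsection{Proofs of Theorems \ref{main}, \ref{second} and \ref{determ}}\label{sub:proofs}
We first deduce the theorems from Proposition \ref{upper}. By Corollary \ref{BZ}, $B/\EW[B]=Z/\EW[Z]$.

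Fix $\delta>0$. Choose $m$ so that $3/m\le\delta$ and so that the error $Cm^{-1/2}$ in Proposition \ref{lower} is at most $\delta$. Take $\eps$ and $K$ from Proposition \ref{upper}, and put $\zeta=\zeta(m,\eps)$.

A sequence of $R_i$-planar surfaces with $R_i\to\infty$ Benjamini-Schramm converges to $\Hy$. So Propositions \ref{local}, \ref{lower} and \ref{upper} provide $R$ such that every $R$-planar $X$ satisfies
\begin{equation}\label{two}
(\zeta-2\delta)n\le\log Z(X)\le(\zeta+3\delta)n+Kk(X)+S(X).
\end{equation}
If $X$ is not $R$-planar, then $n\le C_Rk_R(X)$ by Lemma \ref{thin}. Using Proposition \ref{upper} and \eqref{crude} in that case, we find $K'$ such that, for every $X$,
\[
\log Z(X)\le(\zeta+3\delta)n+K'k_R(X)+S(X).
\]
Proposition \ref{expmom} now gives
\begin{equation}\label{chain}
e^{(\zeta-2\delta)n-o(n)}\le\EW[Z]\le\EW[Z^2]^{1/2}\le e^{(\zeta+3\delta)n+o(n)} .
\end{equation}

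\begin{proof}[Proof of Theorem \ref{second}]
By \eqref{chain}, $1\le\EW[Z^2]/\EW[Z]^2\le e^{10\delta n+o(n)}$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{two} and \eqref{chain}, every $R$-planar surface satisfies $Z(X)\ge e^{-5\delta n-o(n)}\EW[Z]$. Such surfaces have probability tending to $1$. This proves the lower bound, and the upper bound is Markov's inequality. The second formulation follows from \eqref{mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{determ}]
The surfaces $X_i$ are eventually $R$-planar, and both $k(X_i)$ and $S(X_i)$ are $o(g_i)$. By \eqref{two} and \eqref{chain}, $|\log Z(X_i)-\log\mathbb E^{g_i}_{\rm WP}[Z]|\le5\delta n+o(n)$. Since $\delta$ is arbitrary, \eqref{mean} concludes the proof.
\end{proof}

\subsection{Short geodesics}
Let $\gamma_1,\dots,\gamma_k$ be the short geodesics of $X$, with lengths $\ell_i$. Let $E\subset Q(X)$ be the complex span of the $q_{\gamma_i}$, and put
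\[
z_i(q):=\langle q,q_{\gamma_i}\rangle=\int_{\gamma_i}q(\dot\gamma_i)\,ds .
\]
Estimates like (2) and (3) below are familiar in Weil-Petersson geometry \cite{Wol10,BW21}. We include proofs to show that the constants do not depend on $g$.

\begin{lemma}\label{collar}
If $\ell_0$ is small enough, then:
\begin{enumerate}
\item $\sum_i\big(|\re z_i(q)|+\log(1/\ell_i)\,|\im z_i(q)|\big)\le CN(q)$ for all $q\in Q(X)$;
\item the Gram matrix $\mathcal G=(\langle q_{\gamma_i},q_{\gamma_j}\rangle)$ has $\det\mathcal G\ge\prod_i(\ell_i/2)$;
\item $\sup_X|\varphi|\le C\|\varphi\|$ for all $\varphi\in E^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the annular cover of $\gamma_i$ as $\{u=s+\sqrt{-1}\,t\,;\ s\bmod\ell_i,\ |t|<\pi/2\}$, with metric $|du|/\cos t$. The standard collar $\mathcal C_i$ is $\{\cos t>\tanh(\ell_i/2)\}$. These collars embed disjointly in $X$, and each has width at least $\log(1/\ell_i)$; see \cite{Bus10}. If $\psi$ is holomorphic on $\mathcal C_i$, the integral of $\psi/du^2$ is the same over all horizontal circles. Hence
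\begin{equation}\label{period}
\Big|\int_{\gamma_i}\psi(\dot\gamma_i)\,ds\Big|\le\int_{\mathcal C_i}|\psi| .
\end{equation}

(1) By \eqref{period} and Lemma \ref{approx}, $\sum|z_i(q)|\le\|q\|_1\le6N(q)$. Write $q=q_\lambda$. The collars give $\sum\log(1/\ell_i)\,i(\lambda,\gamma_i)\le\ell_X(\lambda)=N(q)$, and \eqref{cos} bounds the imaginary parts.

(2) Unfolding shows that $q_{\gamma_i}$ is the Poincar\'e series of $\frac2\pi du^2$. So $q_{\gamma_i}=\frac2\pi du^2\,\mathbf 1_{\mathcal C_i}+\psi_i$, where $\psi_i$ is holomorphic on every collar. The norm $\|\psi_i\|_1$ is at most the Euclidean area of the annulus outside $\mathcal C_i$, which is at most $C\ell_i^2$. By \eqref{period},
\[
\sum_j\big|\mathcal G_{ij}-\tfrac2\pi\ell_i\delta_{ij}\big|\le C\ell_i^2 .
\]
For small $\ell_0$, the matrix $\mathcal G-\mathrm{diag}(\ell_i/2)$ is therefore diagonally dominant with positive diagonal. It is thus positive semidefinite, which proves (2).

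(3) Put $y=\pi/2-|t|$. Outside the regions $\{y\ge2\ell_i\}$ of the collars, the injectivity radius is bounded below, and the mean value inequality gives $|\varphi|\le C\|\varphi\|$. In particular $|\varphi/du^2|\le C\|\varphi\|\ell_i^{-2}$ on the two circles $y=\ell_i$. Since $z_i(\varphi)=0$, the Fourier series of $\varphi/du^2$ has no constant term. So for $y\ge2\ell_i$,
\[
|\varphi|=|\varphi/du^2|\sin^2y\le C\|\varphi\|\,(y/\ell_i)^2e^{-2\pi y/\ell_i}\le C\|\varphi\| .\qedhere
\]
\end{proof}

\subsection{Truncation}
From now on $q$ is random, with density $e^{-N}/Z(X)$. By (L1), $\E N(q)=n$. This controls $q$ in $L^1$ but not in $L^2$, so we damp $q$ where it tends to be large. For a real linear map $T$ of $Q(X)$, let $T_\perp$ denote its compression to $E^\perp$.

\begin{lemma}\label{trunc}
Given $\delta>0$ and $m\ge4$, there is $M_1>0$ with the following property. Every $X$ admits a positive definite symmetric map $T$ of $Q(X)$ such that
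\[
\E\|Tq\|^2\le M_1n,\qquad\log\det T_\perp\ge-\delta n,\qquad\E N_m(Tq)\le(1+\delta)n .
\]
\end{lemma}

\begin{proof}
Put $p(x)=\E|q|(x)$, so that $\int_Xp\le6n$. Define
\[
w(x)=C\int_{\Hy}e^{-2d(x,y)}p(y)\,dy .
\]
By \eqref{berg} we can choose $C$ so that $p\le w$. Moreover
\[
\int_Xw\le Cn,\qquad|\log w(x)-\log w(y)|\le2d(x,y).
\]
For $M>0$ put $\tau_M=\min(1,M/w)$ and $T\varphi=P(\tau_M\varphi)$. This map is symmetric and positive definite.

By (L2),
\begin{equation}\label{t1}
\E\|Tq\|^2\le\int_X\tau_M^2\,\E|q|^2\le C\int_X\tau_M^2w^2\le CM^2n .
\end{equation}

Next, let $(\varphi_i)$ be a real orthonormal eigenbasis of $T_\perp$. Lemma \ref{collar}(3) implies $\sum_i|\varphi_i|^2\le C$ pointwise. By Jensen's inequality,
\begin{equation}\label{t2}
\log\det T_\perp=\sum_i\log\int_X\tau_M|\varphi_i|^2\ge C\int_X\log\tau_M\ge-\frac CM\int_Xw\ge-\frac{Cn}M .
\end{equation}

Finally, \eqref{berg} gives
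\[
|c(Tq,x)-\tau_M(x)\,c(q,x)|\le C_m\int_{\Hy}e^{-2d(x,y)}|\tau_M(x)-\tau_M(y)|\,|q|(y)\,dy .
\]
The function $F_m$ is Lipschitz and homogeneous, and $0\le\tau_MF_m\le F$. Hence $\E N_m(Tq)\le n+C_mD(M)$, where
\[
D(M)=\int_X\int_{\Hy}e^{-2d(x,y)}|\tau_M(x)-\tau_M(y)|\,p(y)\,dy\,dx .
\]
A direct computation shows that
\[
\int_0^\infty|\tau_M(x)-\tau_M(y)|\,\frac{dM}M=|\log w(x)-\log w(y)|\le2d(x,y).
\]
Since $d\,e^{-2d}$ is integrable on $\Hy$, we obtain $\int_0^\infty D(M)\,dM/M\le Cn$.

Take $M_0=C/\delta$, so that \eqref{t2} is at least $-\delta n$ for all $M\ge M_0$. For any $J>0$, some $M\in[M_0,M_0e^J]$ has $D(M)\le Cn/J$. Choosing $J$ large in terms of $m$ and $\delta$ gives the third inequality. The first follows from \eqref{t1}.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}
It suffices to prove the proposition with $C\delta$ in place of $\delta$, for $\delta<1$. Let $T$ be given by Lemma \ref{trunc}. Write $q=q_E+q_\perp$ according to $Q(X)=E\oplus E^\perp$. Let $\xi$ be an independent standard Gaussian vector of $E$, and put
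\[
Y=Tq+\xi .
\]

We first bound the entropy of $q_E$. The map $q_E\mapsto(z_i(q))_i$ has real Jacobian $\det\mathcal G$. By subadditivity of entropy and (L3),
\[
\Ent(q_E)\le\sum_i\big(\log(2e\,\E|\re z_i|)+\log(2e\,\E|\im z_i|)\big)-\log\det\mathcal G .
\]
Apply $\log x\le\delta x+\log(1/\delta)$ to the numbers $\E|\re z_i|$ and $\log(1/\ell_i)\,\E|\im z_i|$. Parts (1) and (2) of Lemma \ref{collar} then give
\begin{equation}\label{e1}
\Ent(q_E)\le C\delta n+C_\delta k+S(X).
\end{equation}

Now condition on $q_E$. The $E^\perp$-component of $Y$ is a translate of $T_\perp q_\perp$, so it determines $q$. Given $q$, the $E$-component of $Y$ is a translate of $\xi$. By the chain rule,
\[
\Ent(Y)\ge\Ent(Y\mid q_E)=\Ent(q_\perp\mid q_E)+\log\det T_\perp+\Ent(\xi).
\]
Since $\Ent(\xi)\ge0$, this yields
\begin{equation}\label{e2}
\Ent(q)\le\Ent(Y)+\Ent(q_E)+\delta n .
\end{equation}

We have $\E\|\xi\|^2=2k\le n$. By \eqref{crude}, subadditivity of $N_m$, and Lemmas \ref{approx} and \ref{trunc},
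\[
\E\|Y\|^2\le(M_1+1)n,\qquad\E\,\Phi_m(Y)\le(1+\delta+3/m)n+C\sqrt{nk}.
\]
Choose $\eps=\delta/(M_1+1)$. Using (L3) and $\sqrt{nk}\le\delta n+k/\delta$, we get
\begin{equation}\label{e3}
\Ent(Y)\le\log Z_{m,\eps}+(1+C\delta+3/m)n+C_\delta k .
\end{equation}

Finally, $\log Z=\Ent(q)-n$ by (L1) and (L3). Combining \eqref{e1}, \eqref{e2} and \eqref{e3} gives
\[
\log Z\le\log Z_{m,\eps}+(C\delta+3/m)n+C_\delta k+S(X),
\]
as required.\qed

\section{Further questions}\label{sec:q}

\subsection{Fluctuations}
Our method gives the factor $e^{o(g)}$ in Theorems \ref{main} and \ref{second} and does not determine the subexponential terms.

\begin{question}
Is $\EW[B^2]/\EW[B]^2$ bounded? Does $B/\EW[B]$ converge in law?
\end{question}

\subsection{Extremal surfaces}
There is no power of $g$ in \eqref{mean}, so the limit in Theorem \ref{determ} may come from an exact inequality.

\begin{question}
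Does every $X\in\M_g$ satisfy $(6g-6)!\,B(X)\ge(3/\pi^2)^{2g-2}$?
\end{question}

\subsection{Finite lengths}
In \eqref{count}, the length tends to infinity before the genus does.

\begin{question}
For a generic $X\in\M_g$, how large must $L$ be, in terms of $g$, for \eqref{count} to hold up to a factor $e^{o(g)}$?
\end{question}

\end{document}
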